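# On Kernels for Treewidth-η Deletion and Planar 𝓕-Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study kernels for $\mathcal F$-Deletion, which asks whether $k$ vertices can be deleted from a graph so that no member of a fixed finite family $\mathcal F$ remains as a minor. If $\mathcal F$ contains a planar graph, the problem is known to have a polynomial kernel of unspecified degree. We give a kernel with $\mathcal O(k^{r+1}\log^2k)$ vertices and edges, where $r$ can be read off directly from $\mathcal F$. For Treewidth-$\eta$ Deletion with $\eta\ge1$ the bound is $\mathcal O(k^{\eta+1}\log^2k)$, and we prove that the exponent $\eta+1$ is optimal unless coNP $\subseteq$ NP/poly. The optimal exponent was previously known only for $\eta\le1$. We also obtain nearly cubic kernels for deletion to outerplanar and to $K_{2,p}$-minor-free graphs.

## 1 Introduction

Many vertex deletion problems have a minor-closed target class. For a finite family of graphs $\mathcal F$, the $\mathcal F$-Deletion problem asks for at most $k$ vertices whose removal leaves a graph with no minor from $\mathcal F$. The target class has bounded treewidth exactly when $\mathcal F$ contains a planar graph [16], and this case is called Planar $\mathcal F$-Deletion. Its main example is Treewidth-$\eta$ Deletion, where the remaining graph must have treewidth at most $\eta$. For $\eta=0$ this is Vertex Cover, and for $\eta=1$ it is Feedback Vertex Set.

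As for approximation, Fomin, Lokshtanov, Misra, and Saurabh [10] gave a randomized constant-factor algorithm for Planar $\mathcal F$-Deletion, and Gupta et al. [13] gave a deterministic one. With $k$ as the parameter, Kim et al. [14] solve the problem in time $2^{\mathcal O(k)}n^2$.

Our subject is the size of kernels. Fomin et al. [10] proved that Planar $\mathcal F$-Deletion has a kernel of size $f(\mathcal F)\cdot k^{g(\mathcal F)}$. Giannopoulou et al. [12] pointed out that the degree $g$ was not known to be computable. For Treewidth-$\eta$ Deletion the best bound we are aware of is $k^{\mathcal O(\eta)}$, with an unspecified constant in the exponent (see Ghazy et al. [11]).

The known lower bounds assume coNP $\not\subseteq$ NP/poly. Dell and van Melkebeek [7] excluded size $\mathcal O(k^{2-\varepsilon})$, which matches the quadratic kernels for Vertex Cover and Feedback Vertex Set [21]. For $\eta\ge2$, Giannopoulou et al. [12] excluded size $\mathcal O(k^{(\eta+1)/2-\varepsilon})$ for Treewidth-$\eta$ Deletion. They asked for a characterization of the families that have *uniform* kernels, that is, kernels whose exponent does not depend on the family.

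Explicit exponents have been obtained one case at a time. Schols [19] gave a kernel with $\mathcal O(k^{41})$ vertices for Treewidth-2 Deletion. Donkers, Jansen, and Włodarczyk [8] gave one of size $\mathcal O(k^4)$ for Outerplanar Deletion. Lochet and Sharma [15] achieved $\mathcal O(k^{10})$ vertices for families of connected graphs containing some $K_{2,p}$. Uniform kernels are also known for hitting $\theta_c$-minors [9] and for Treedepth-$\eta$ Deletion [12].

Our starting point is the uniform kernel of Červený, Choudhary, and Suchý [3] for $d$-Path Vertex Cover, which builds on the work of Dell and Marx [6]. They classify *requests* by the number of disjoint subtrees of a shallow forest that satisfy them. An exchange argument then shows that a solution has few vertices below any node, so few witnesses have to be marked for each *sub-request*. We carry this scheme over from paths to minors.

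**Our contribution.** Let $r(\mathcal F)$ be the least integer $r\ge1$ such that

- some member of $\mathcal F$ becomes a disjoint union of paths after deleting at most $r$ vertices, and
- some member of $\mathcal F$ has a vertex cover of size at most $r+1$.

For every finite $\mathcal F$ containing a planar graph, we give a kernel with $\mathcal O(k^{r(\mathcal F)+1}\log^2k)$ vertices and edges (Theorem 16). The members of $\mathcal F$ need not be connected. The table lists some special cases.

| Target class | Previous bound | Our bound |
|---|---|---|
| treewidth at most $\eta$, for $\eta\ge3$ | $k^{\mathcal O(\eta)}$ [10, 11] | $\mathcal O(k^{\eta+1}\log^2k)$ |
| treewidth at most 2 | $\mathcal O(k^{41})$ [19] | $\mathcal O(k^3\log^2k)$ |
| $K_{2,p}$-minor-free | $\mathcal O(k^{10})$ [15] | $\mathcal O(k^3\log^2k)$ |
| outerplanar | $\mathcal O(k^4)$ [8] | $\mathcal O(k^3\log^2k)$ |
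| $\ell$-outerplanar | $k^{g(\ell)}$ [10] | $\mathcal O(k^4\log^2k)$ |

We also raise the exponent in the lower bound for Treewidth-$\eta$ Deletion from $(\eta+1)/2$ to $\eta+1$ (Theorem 20). This determines the optimal exponent for every $\eta$. Finally, we answer the question on uniform kernels for collections of families of connected graphs that are closed under adding forbidden minors (Theorem 21).

## 2 Preliminaries

Graphs are finite, simple, and undirected. See Cygan et al. [5] for kernels and tree decompositions. We write $G\setminus S$ for deleting a vertex set and $G-e$ for deleting an edge. The set $N(A)$ consists of the vertices outside $A$ with a neighbor in $A$. A nonempty vertex set is *connected* if it induces a connected graph. We let $[i]=\{1,\dots,i\}$.

A graph has an *$\mathcal F$-minor* if some member of $\mathcal F$ is a minor of it. A *solution* for $G$ is a set $S$ such that $G\setminus S$ has no $\mathcal F$-minor, and $\mathrm{opt}(G)$ is the minimum size of a solution.

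| $\mathcal F$-Deletion | |
|---|---|
| Input: | A graph $G=(V,E)$ and an integer $k\ge0$. |
| Question: | Is $\mathrm{opt}(G)\le k$? |

Until the end of Section 4, we fix a finite family $\mathcal F$ of nonempty graphs, one of which is planar. Constants, including those in $\mathcal O(\cdot)$ and in running times, may depend on $\mathcal F$. Let $r=r(\mathcal F)$, and let $h$ be the largest number of vertices of a member of $\mathcal F$. By [16], there is a constant $\omega\ge1$ such that every graph without an $\mathcal F$-minor has treewidth less than $\omega$. Put $\nu=h^2|\mathcal F|$.

Containment of a fixed minor can be tested in polynomial time [17]. Instances with $k\le1$ or $|V|\le k$ can therefore be solved directly, and we assume $n=|V|>k\ge2$.

Statements marked with (★) are proved in the appendix. The definition of $r$ enters the kernel only through the next observation.

**Observation 1 (★).** *Let $t=(h+1)^h+r^2$, and let $T$ be a set of $r$ vertices of a graph $H$. Suppose that one component of $H\setminus T$ contains $t$ pairwise disjoint connected sets $C$ with $T\subseteq N(C)$. Then $H$ has an $\mathcal F$-minor.*

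**Observation 2 (★).** *If a graph $J$ with at most $j$ vertices is a minor of $H$, then $J$ is a minor of a subgraph of $H$ with maximum degree at most $j$ and at most $j$ components.*

**Proposition 3 (★).** *In polynomial time we can either conclude that $\mathrm{opt}(G)>k$, or find a solution $X$ of size $\mathcal O(k)$ with the following property. If a component $J$ of a member of $\mathcal F$ is a minor of $G\setminus X$, then $G$ has $k+3\omega\nu+1$ pairwise disjoint connected sets, each inducing a graph with a $J$-minor.*

We use two known tools.

**Lemma 4 (Expansion Lemma [9]).** *Let $q\ge1$. Consider a bipartite graph with nonempty sides $W$ and $L$, where $|L|\ge q|W|$ and no vertex of $L$ is isolated. In polynomial time one can find nonempty sets $W'\subseteq W$ and $L'\subseteq L$ with $N(L')\subseteq W'$, and assign to each vertex of $W'$ exactly $q$ of its neighbors in $L'$, with no neighbor assigned twice.*

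A vertex set $Y$ is a *$\beta$-protrusion* if $G[Y]$ has treewidth at most $\beta$ and at most $\beta$ vertices of $Y$ have a neighbor outside $Y$. An *$(\alpha,\beta)$-protrusion decomposition* is a partition $P_0,\dots,P_\ell$ of $V$ with $|P_0|,\ell\le\alpha$ such that, for every $i\ge1$, we have $N(P_i)\subseteq P_0$ and $P_i\cup N(P_i)$ is a $\beta$-protrusion.

**Lemma 5 (Sharma and Włodarczyk [20]).** *Fix $\beta$. Given $G$, $k$, and an $(\alpha,\beta)$-protrusion decomposition of $G$, one can compute in polynomial time a graph $G'$ with $\mathcal O(\alpha+k)$ vertices such that $\min(\mathrm{opt}(G),k+1)=\min(\mathrm{opt}(G'),k+1)$.*

## 3 General Properties of Solutions

Let $X$ be the set found by Proposition 3. An edge is *crossing* if exactly one of its endpoints is in $X$. In view of Lemma 5, our task is to reduce the number of crossing edges.

For a crossing edge $e$, an *$e$-solution* is a minimum solution for $G-e$ that has size at most $k$. Deleting $e$ is safe if the existence of an $e$-solution implies $\mathrm{opt}(G)\le k$. In Sections 3 and 4, neighborhoods are always taken in $G$.

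We first prove an exchange lemma. It plays the role of the exchange lemma of [3], and a similar bound underlies the near-protrusions of [10]. It is immediate when all members of $\mathcal F$ are connected. For disconnected members we follow an idea of [20].

**Observation 6 (★).** *Let $H$ have treewidth less than $\omega$. Let each of $\mathcal D_1,\dots,\mathcal D_j$ be a family of at least $3\omega j$ pairwise disjoint connected sets in $H$. Then there are a set $Z$ of at most $\omega j$ vertices and $j$ distinct components of $H\setminus Z$, the $i$-th of which contains a member of $\mathcal D_i$.*

**Lemma 7.** *Let $\gamma=\omega\nu$. For every $e$-solution $S$ and every $A\subseteq V\setminus X$,*
$$|S\cap A|\le|N(A)\setminus S|+\gamma .$$

*Proof.* Let $G'=G-e$. Let $\mathcal J$ consist of those components of members of $\mathcal F$ that are minors of $G\setminus X$. For $J\in\mathcal J$, at least $3\omega\nu$ of the sets from Proposition 3 avoid $S$ and do not contain both endpoints of $e$. Take $h$ copies of this family for each $J$, which gives at most $\nu$ families. Observation 6, applied to $G'\setminus S$, yields a set $Z$ with $|Z|\le\gamma$ such that every $J\in\mathcal J$ is a minor of at least $h$ components of $G'\setminus(S\cup Z)$.

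We claim that $S^*=(S\setminus A)\cup N(A)\cup Z$ is a solution for $G'$. Suppose that $F\in\mathcal F$ is a minor of $G'\setminus S^*$. Choose pairwise disjoint connected sets of this graph, one for each component of $F$, that contain the respective components as minors. There are at most $h$ such sets. As $N(A)\subseteq S^*$, each is contained in $A$ or disjoint from $A$.

A set disjoint from $A$ avoids $S\cup Z$, so it lies in a single component of $G'\setminus(S\cup Z)$. A set contained in $A$ represents some $J\in\mathcal J$. Replace the sets of the latter kind, one by one, by components of $G'\setminus(S\cup Z)$ that have the required minor and are not yet in use. This is possible since there are $h$ candidates each time and at most $h-1$ are in use. We obtain $F$ as a minor of $G'\setminus S$, a contradiction.

Since $S$ is minimum, $|S|\le|S^*|\le|S|-|S\cap A|+|N(A)\setminus S|+\gamma$. ∎

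Next we determine which edges matter at a small boundary. Put $b=r+6\omega$ and $c=b+\gamma$.

A *boundaried graph* is a graph with a sequence of at most $b$ distinct vertices, called its boundary. If $H$ and $K$ have boundaries of equal length, then $H\oplus K$ arises from their disjoint union by identifying corresponding boundary vertices and merging parallel edges. Boundaried graphs $H_1,H_2$ with boundaries of equal length have the same *type* if
$$\min(\mathrm{opt}(H_1\oplus K),c+1)=\min(\mathrm{opt}(H_2\oplus K),c+1)\quad\text{for all }K.$$

For each $j\le c$, the class of graphs with $\mathrm{opt}\le j$ is minor-closed. It has finitely many forbidden minors [18], so it is definable in monadic second-order logic. By Courcelle's recognizability theorem [4], a definable property splits the graphs with a given boundary length into finitely many classes according to their behavior under $\oplus$. Hence there are finitely many types.

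Fix a set $\mathcal K$ with one representative of each type. As $\oplus$ is symmetric, it suffices to check the displayed equality for $K\in\mathcal K$. Types can thus be computed in polynomial time by minor testing, with $\mathcal K$ built into the algorithm.

For disjoint $A,B\subseteq V$ with $|B|\le b$, let $G\langle A,B\rangle$ be the graph $G[A\cup B]$ with boundary $B$, listed in a fixed order of $V$. An edge between $A$ and $B$ is *critical for $(A,B)$* if deleting it changes the type of $G\langle A,B\rangle$.

**Lemma 8.** *Only $\mathcal O(1)$ edges are critical for $(A,B)$.*

*Proof.* Let $H=G\langle A,B\rangle$. Let $h'$ bound the number of vertices of the forbidden minors of the classes $\mathrm{opt}\le j$ for $j\le c$. Consider $K\in\mathcal K$ and $j\le c$ with $\mathrm{opt}(H\oplus K)>j$. By Observation 2, we can fix a subgraph $L_{K,j}$ of $H\oplus K$ with maximum degree at most $h'$ and $\mathrm{opt}(L_{K,j})>j$.

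If $e$ is critical, then $\mathrm{opt}((H\oplus K)-e)\le j<\mathrm{opt}(H\oplus K)$ for some $K\in\mathcal K$ and $j\le c$. Hence $e$ is an edge of $L_{K,j}$ incident with $B$. There are at most $|\mathcal K|(c+1)bh'$ such edges. ∎

**Lemma 9.** *Let $S$ be an $e$-solution, let $A\subseteq V\setminus X$, and let $B\subseteq V\setminus(A\cup S)$ satisfy $|B|\le b$ and $N(A)\setminus S\subseteq B$. If $e$ joins $A$ to $B$ and is not critical for $(A,B)$, then $\mathrm{opt}(G)\le k$.*

*Proof.* Let $K$ be $G\setminus(A\cup S)$ with boundary $B$. Then $G\langle A,B\rangle\oplus K=G\setminus(S\setminus A)$. After deleting $e$, this graph has the solution $S\cap A$, and $|S\cap A|\le c$ by Lemma 7. As $e$ is not critical, $\mathrm{opt}(G\setminus(S\setminus A))\le|S\cap A|$. Hence $\mathrm{opt}(G)\le|S|\le k$. ∎

## 4 𝓕-Deletion Kernel with $\mathcal O(k^{r+1}\log^2k)$ Edges

*The idea of the approach.* We mark some crossing edges and show that any one unmarked crossing edge can be deleted. The kernel of [3] uses a depth-first search forest of constant depth. Since $G\setminus X$ may contain long paths, we instead split it recursively into connected pieces with few neighbors outside $X$. The resulting tree has logarithmic depth.

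A request is a set of $r$ vertices of $X$, and it is satisfied by the pieces adjacent to all of them. If a solution avoids a request, Observation 1 limits how these pieces can be linked. Together with the Expansion Lemma, this leaves $\mathcal O(k\log^2n)$ pieces that need individual attention. For $r=1$, this step resembles the degree reductions in [21, 9].

It remains to handle pieces with fewer than $r$ undeleted neighbors in $X$. Such a piece can be replaced by a sibling of the same type. Keeping $k$ spare siblings each time would cost another factor of $k$. However, by Lemma 7, a solution can damage many siblings only if their parent has many undeleted neighbors in $X$. The parent then satisfies many requests, and we charge the spare siblings to those requests.

*Formal definitions.* We use a rooted tree whose nodes are vertex sets. Each node $P$ has a *separator* $\sigma(P)\subseteq P$, and its children are the vertex sets of the components of $G[P\setminus\sigma(P)]$. The root is $V\setminus X$ and has an empty separator. All other nodes are called *pieces*. The root is a separate node even if its only child is the same set. The construction below is the standard one for decompositions of logarithmic depth (cf. [1]).

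**Observation 10 (★).** *The separators can be chosen in polynomial time so that every piece $C$ satisfies $1\le|\sigma(C)|\le2\omega$ and $|N(C)\setminus X|\le4\omega$, and each child of $C$ has at most $|C|/2$ vertices.*

Any two pieces are disjoint or nested, and a chain of nested pieces has at most $D=1+\log_2n$ members. Every vertex outside $X$ lies in exactly one separator. For a node $P$, let
$$\mathrm{bag}(P)=\sigma(P)\cup(N(P)\setminus X).$$
This set has at most $6\omega$ vertices and is disjoint from the children of $P$. Moreover, $N(P\setminus\sigma(P))\subseteq X\cup\mathrm{bag}(P)$.

A *request* is a set $T\subseteq X$ of size $r$. A piece $C$ *satisfies* $T$ if $T\subseteq N(C)$. A piece is *$T$-heavy* if it contains $t+1$ pairwise disjoint pieces satisfying $T$. Both properties pass from a piece to the pieces containing it. The request $T$ is *resolved* if there are $k+1$ pairwise disjoint $T$-heavy pieces. These conditions are easy to test, since the largest number of disjoint members of a family of pieces equals the number of its inclusion-minimal members.

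For an unresolved request $T$, let
$$W_T=(X\setminus T)\cup\bigcup_{C\text{ is }T\text{-heavy}}\sigma(C).$$
Let $\mathcal L_T$ consist of the inclusion-maximal pieces among those that satisfy $T$ and are not $T$-heavy. The members of $\mathcal L_T$ are pairwise disjoint and avoid $W_T$. Every piece properly containing some $C\in\mathcal L_T$ is $T$-heavy, so $N(C)\subseteq T\cup W_T$. Put $q=t+r+\gamma+2$.

**Observation 11 (★).** *In polynomial time we can find $W'_T\subseteq W_T$ and $\mathcal L'_T\subseteq\mathcal L_T$ such that*

- *(a) $|\mathcal L_T\setminus\mathcal L'_T|\le q|W_T|$;*
- *(b) $N(C)\subseteq T\cup W'_T$ for every $C\in\mathcal L'_T$;*
- *(c) each $z\in W'_T$ is assigned $q$ pieces of $\mathcal L'_T$ adjacent to $z$, and no piece is assigned twice.*

Let $A_T$ be the union of the pieces in $\mathcal L'_T$. Let $\mathcal Y_T$ be the set of pieces that satisfy $T$ and are not contained in $A_T$.

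A *sub-request* is a pair $(P,B)$, where $P$ is a node, $B\subseteq X\cup\mathrm{bag}(P)$, and $|B\cap X|<r$. In particular, $|B|\le b$. If $P$ is a piece, the *weight* $w(P,B)$ is the number of unresolved requests $T$ with $B\cap X\subseteq T$ and $P\in\mathcal Y_T$. If $P$ is the root, then $w(P,B)=|X|+1$.

*Description of the algorithm.* Put $\mu=(h+1)b+h+\gamma+1$.

> **Algorithm 1: procedure Mark**
>
> 1. For each unresolved request $T$, mark the edges critical for $(A_T,T)$.
> 2. For each unresolved request $T$ and each $P\in\mathcal Y_T$, mark all edges between $T$ and $\sigma(P)$.
> 3. For each sub-request $(P,B)$ and each type $\tau$, consider the children $C$ of $P$ such that $G\langle C,B\rangle$ has type $\tau$. *Select* $\mu\cdot w(P,B)$ of them, or all of them if there are fewer. For each selected $C$, mark the edges critical for $(C,B)$.

There are polynomially many requests and sub-requests, so the procedure runs in polynomial time.

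**Reduction Rule 1.** *If **Mark** leaves a crossing edge unmarked, delete one such edge.*

After each application we recompute everything, including $X$. We first show what a solution avoiding a request must delete (Lemma 12). Then we prove that the rule is safe (Lemma 13) and count the marked edges (Lemma 14).

**Lemma 12.** *Let $S$ be an $e$-solution and $T$ a request disjoint from $S$. Then $T$ is unresolved and $N(A_T)\setminus S\subseteq T$.*

*Proof.* Let $v$ be the endpoint of $e$ outside $X$. Every piece remains connected in $G-e$, and a piece not containing $v$ keeps all its incident edges.

If $T$ is resolved, some $T$-heavy piece avoids $S$. It contains $t$ disjoint pieces that satisfy $T$ and avoid $v$. By Observation 1, $(G-e)\setminus S$ has an $\mathcal F$-minor, a contradiction.

For the second assertion, it suffices by Observation 11(b) to prove $W'_T\subseteq S$. Suppose that $U=W'_T\setminus S$ is nonempty. Let $A$ be the union of the pieces assigned to vertices of $U$. Then $N(A)\setminus S\subseteq T\cup U$, and Lemma 7 gives
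$$|S\cap A|\le r+|U|+\gamma\le(r+\gamma+1)|U|.$$
So for some $z\in U$, at most $r+\gamma+1$ of the $q$ pieces assigned to $z$ meet $S$. At most one more contains $v$. At least $t$ pieces remain. They satisfy $T$ in $G-e$, and together with $z$ they form a connected set of $(G-e)\setminus(S\cup T)$. Observation 1 again gives a contradiction. ∎

**Lemma 13.** *If $e$ is an unmarked crossing edge, then $\mathrm{opt}(G)\le k$ if and only if $\mathrm{opt}(G-e)\le k$.*

*Proof.* The forward implication is clear. For the converse, let $S$ be an $e$-solution and write $e=xv$ with $x\in X$. If $S$ contains $x$ or $v$, it is a solution for $G$. So assume $x,v\notin S$.

Suppose first that $v\in A_T$ for some request $T$ disjoint from $S$. By Lemma 12, $x\in N(A_T)\setminus S\subseteq T$. Since Step 1 did not mark $e$, Lemma 9 applied to $(A_T,T)$ gives $\mathrm{opt}(G)\le k$.

Assume now that there is no such request. For a node $P$, let $Q(P)=(N(P)\cap X)\setminus S$. Our assumption and Lemma 12 imply:

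> (∗) If a piece $P$ contains $v$ and $T\subseteq Q(P)$ has size $r$, then $T$ is unresolved and $P\in\mathcal Y_T$.

Let $C_0,C_1,\dots,C_m$ be the path in the tree from the root to the piece with $v\in\sigma(C_m)$. Then $Q(C_0)\supseteq\dots\supseteq Q(C_m)\ni x$. If $|Q(C_m)|\ge r$, we can apply (∗) to $C_m$ and a request containing $x$, so Step 2 would have marked $e$. Hence there is a least $i\ge1$ with $|Q(C_i)|<r$. Put
$$C=C_i,\qquad P=C_{i-1},\qquad B=N(C)\setminus S.$$
Then $B\cap X=Q(C)$, the pair $(P,B)$ is a sub-request, and $e$ joins $C$ to $B$. Writing $w=w(P,B)$, we claim that
$$w\ge1\quad\text{and}\quad|Q(P)|\le rw.\tag{1}$$
This is clear if $P$ is the root. Otherwise $|Q(P)|\ge r$ by the choice of $i$. Choose a set $U$ of size $r-1$ with $Q(C)\subseteq U\subseteq Q(P)$. By (∗), the request $U\cup\{y\}$ is counted in $w$ for every $y\in Q(P)\setminus U$. Thus $w\ge|Q(P)|-r+1\ge1$, which gives (1).

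If Step 3 selected $C$ for $(P,B)$, then $e$ is not critical for $(C,B)$, and Lemma 9 finishes the proof. Otherwise Step 3 selected $\mu w$ other children $C'$ such that $G\langle C',B\rangle$ has the same type as $G\langle C,B\rangle$. We show that in this case $S$ itself is a solution for $G$.

Suppose it is not. By Observation 2, $G\setminus S$ has a subgraph $L$ with an $\mathcal F$-minor, maximum degree at most $h$, and at most $h$ components. Let $A=P\setminus\sigma(P)$ be the union of the children of $P$. As $N(A)\setminus S\subseteq Q(P)\cup\mathrm{bag}(P)$, (1) gives $|N(A)\setminus S|\le bw$. We count the children of $P$ met by $S$ or $L$.

- By Lemma 7, the set $S$ meets at most $bw+\gamma$ children.
- A child met by $L$ contains a whole component of $L$, or is joined to $N(A)\setminus S$ by an edge of $L$. So $L$ meets at most $h+hbw$ children.

The total is less than $\mu w$. Therefore one of the $\mu w$ selected children $C'$ avoids both $S$ and $L$.

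Let $K$ be $G\setminus(S\cup C\cup C')$ with boundary $B$. Since $L$ avoids $S\cup C'$ and $N(C)\setminus S=B$, the graph $L$ is a subgraph of $G\langle C,B\rangle\oplus K$. This graph therefore has an $\mathcal F$-minor, and by equality of types so does $G\langle C',B\rangle\oplus K$. The latter is a subgraph of $G\setminus(S\cup C)$, which is a subgraph of $(G-e)\setminus S$ because $v\in C$. This contradicts the choice of $S$. ∎

**Lemma 14.** *The procedure **Mark** marks $\mathcal O(k^{r+1}\log^2n)$ edges.*

*Proof.* Let $T$ be unresolved. There are at most $k$ inclusion-minimal $T$-heavy pieces, so at most $kD$ pieces are $T$-heavy. Hence $|W_T|=\mathcal O(kD)$.

Every member of $\mathcal Y_T$ that is not $T$-heavy is contained in some $C\in\mathcal L_T\setminus\mathcal L'_T$. As $C$ is not $T$-heavy, it contains at most $t$ inclusion-minimal pieces satisfying $T$, and so at most $tD$ pieces satisfying $T$. By Observation 11(a),
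$$|\mathcal Y_T|\le kD+q|W_T|\cdot tD=\mathcal O(kD^2).$$
There are $\mathcal O(k^r)$ requests, so the sum $y=\sum_T|\mathcal Y_T|$ over the unresolved ones is $\mathcal O(k^{r+1}D^2)$.

By Lemma 8, Step 1 marks $\mathcal O(k^r)$ edges. Step 2 marks at most $2\omega ry$ edges. By Lemma 8 and the finiteness of the number of types, the number of edges marked in Step 3 is at most a constant times the total weight of the sub-requests.

The root has $\mathcal O(k^{r-1})$ sub-requests, of total weight $\mathcal O(k^r)$. The total weight of the others is at most the number of triples $(T,P,B)$ with $P\in\mathcal Y_T$ and $B\subseteq T\cup\mathrm{bag}(P)$. This is at most $2^by$. ∎

**Observation 15 (★).** *If $G$ has $m$ crossing edges, an $(\mathcal O(k+m),2\omega)$-protrusion decomposition of $G$ can be found in polynomial time.*

Combining these statements gives the kernel.

**Theorem 16.** *For every finite family $\mathcal F$ containing a planar graph, $\mathcal F$-Deletion has a kernel with $\mathcal O(k^{r(\mathcal F)+1}\log^2k)$ vertices and edges.*

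*Proof.* Apply Reduction Rule 1 exhaustively. If the instance is decided at any point, output an equivalent instance of constant size. Otherwise, by Lemmas 13 and 14, we reach an equivalent instance $(G,k)$ with $\mathcal O(k^{r+1}\log^2n)$ crossing edges. Observation 15 and Lemma 5 give an equivalent instance $(G',k)$ with $\mathcal O(k^{r+1}\log^2n)$ vertices. If $G'$ has fewer vertices than $G$, restart with $(G',k)$. If not, output $(G,k)$.

Each restart decreases the number of vertices, so the running time is polynomial. The output satisfies $n=\mathcal O(k^{r+1}\log^2n)$. Since $\log^2n=\mathcal O(\sqrt n)$, we get $n=\mathcal O(k^{2r+2})$ and hence $\log n=\mathcal O(\log k)$. This proves the bound on vertices and on crossing edges. Finally, $G[X]$ has $\mathcal O(k^2)$ edges and $G\setminus X$ has at most $\omega n$ edges. ∎

**Corollary 17.** *The following problems have kernels with the stated numbers of vertices and edges:*

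- *(a) Treewidth-$\eta$ Deletion for $\eta\ge1$: $\mathcal O(k^{\eta+1}\log^2k)$;*
- *(b) $\mathcal F$-Deletion with $K_{2,p}\in\mathcal F$, including Outerplanar Deletion: $\mathcal O(k^3\log^2k)$;*
- *(c) deletion to any minor-closed class of planar graphs of bounded treewidth, such as the $\ell$-outerplanar graphs: $\mathcal O(k^4\log^2k)$.*

*Proof.* In each case there are finitely many forbidden minors [18], and one of them is planar. In (a), one of them is $K_{\eta+2}$. Deleting $\eta$ of its vertices leaves an edge, so $r\le\eta$. In (b), $K_{2,p}$ has a vertex cover of size 2, so $r\le2$. In (c), some forbidden minor is a minor of $K_5$, so $r\le3$. ∎

## 5 Kernelization Lower Bound for Treewidth-η Deletion

A *compression* is defined like a kernel, except that its output may be an instance of a different problem. We use the following standard criterion.

**Lemma 18 ([7]; in this form see [6, 2]).** *Let $\Pi$ be a parameterized problem and $d\ge2$ an integer. Suppose that a polynomial-time algorithm maps any $M$ instances of an NP-hard problem, each of size at most $s$, to one instance of $\Pi$ with parameter at most $M^{1/d}\cdot\mathrm{poly}(s)$. Suppose also that the output is a YES instance exactly when some input is. Then for no $\varepsilon>0$ does $\Pi$ have a compression to $\mathcal O(k^{d-\varepsilon})$ bits, unless coNP $\subseteq$ NP/poly.*

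Our basic gadget is due to Giannopoulou et al. [12]. It is a clique in which only $d$ vertices can remain, with extra vertices that forbid chosen $d$-sets. Their reduction uses a linear number of cliques of linear size, which halves the exponent. We compose directly, so that the number of cliques does not depend on the number of instances.

Fix $d\ge2$ and take $M$ instances of 3-Coloring. Let $u=\lceil M^{1/d}\rceil$. By repeating instances and adding isolated vertices, we may assume that they are graphs $H_z$, for $z\in[u]^d$, on a common vertex set $[m]$ with $m\ge3$. We build a graph $G^\circ$ in three steps.

1. For each two-element set $f\subseteq[m]$, create a clique $V_f$ on the $9du$ vertices $(f,i,a,\varphi)$, where $i\in[d]$, $a\in[u]$, and $\varphi\colon f\to[3]$.
2. For $z\in[u]^d$ and $\varphi\colon f\to[3]$, let $R(f,z,\varphi)=\{(f,i,z_i,\varphi):i\in[d]\}$. Call this set *good* if $f\notin E(H_z)$ or $\varphi$ is injective. All other $d$-subsets of $V_f$ are *bad*. For each bad set, add a *guard* vertex adjacent exactly to that set.
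3. For $f\ne f'$, join $(f,i,a,\varphi)$ and $(f',i',a',\varphi')$ by a *conflict edge* if $i=i'$ and $a\ne a'$, or if $\varphi$ and $\varphi'$ disagree on $f\cap f'$.

The graph $G^*$ arises from $G^\circ$ by extending each conflict edge to a $K_{d+1}$ with $d-1$ new vertices. Put $k=\binom m2(9du-d)$. Both graphs can be built in polynomial time, and $k\le M^{1/d}\cdot\mathrm{poly}(m)$.

Let $\mathcal C_d$ be the class of graphs of treewidth at most $d-1$ in which every component has a vertex cover of size at most $d$. It will be needed in Section 6.

**Lemma 19.** *Statements (i) and (ii) below are equivalent. For $d\ge3$, they are also equivalent to (iii).*

- *(i) Some $H_z$ is 3-colorable.*
- *(ii) There is a set $S$ with $|S|\le k$ such that $G^*\setminus S$ has treewidth at most $d-1$.*
- *(iii) There is a set $S$ with $|S|\le k$ such that $G^\circ\setminus S\in\mathcal C_d$.*

*Proof.* Let $\psi$ be a proper 3-coloring of $H_z$. From each $V_f$, delete everything except the good set $R(f,z,\psi|_f)$. The deleted set $S$ has size $k$ and meets every conflict edge. Each guard keeps at most $d-1$ neighbors, since its bad set differs from the remaining good set.

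Thus each component of $G^\circ\setminus S$ is an isolated vertex, or a $K_d$ with pairwise nonadjacent vertices of degree at most $d-1$ attached to it. This proves (iii). The graph $G^*\setminus S$ has in addition copies of $K_{d-1}$, each with at most one outside neighbor. Its treewidth is still at most $d-1$, which proves (ii).

Conversely, let $S$ be as in (ii), or as in (iii) with $d\ge3$. No $K_{d+1}$ remains, so $S$ contains at least $9du-d$ vertices of each $V_f$. This exhausts the budget. Hence exactly $d$ vertices remain in each $V_f$, and $S$ contains no vertex outside these cliques. The guards force the remainder of $V_f$ to be a good set $R(f,z^f,\varphi_f)$.

No conflict edge remains. In case (ii), it would lie in a remaining $K_{d+1}$. In case (iii), it would put two disjoint copies of $K_d$ into one component, whose vertex covers would have size at least $2d-2>d$. Consequently all $z^f$ equal a single $z$, and all $\varphi_f$ are restrictions of a single map $\psi\colon[m]\to[3]$. Since the remaining sets are good, $\psi$ properly colors $H_z$. ∎

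Lemmas 18 and 19 with $d=\eta+1$ show that the exponent in Corollary 17(a) is optimal.

**Theorem 20.** *Let $\eta\ge1$ and $\varepsilon>0$. Unless coNP $\subseteq$ NP/poly, Treewidth-$\eta$ Deletion has no compression, and hence no kernel, with $\mathcal O(k^{\eta+1-\varepsilon})$ bits.*

## 6 A Dichotomy for Uniform Kernels

Let $\mathrm{vc}(\mathcal F)$ be the smallest vertex cover number of a member of $\mathcal F$. A collection $\mathfrak F$ of families has *uniform kernels* if there is a single exponent $\kappa$ such that $\mathcal F$-Deletion has a kernel of size $\mathcal O(k^\kappa)$ for every $\mathcal F\in\mathfrak F$. The hidden constant may depend on $\mathcal F$.

**Theorem 21.** *Let $\mathfrak F$ be a collection of finite families of connected graphs, each containing a planar graph. Suppose that adding a connected graph to a family in $\mathfrak F$ always gives a family in $\mathfrak F$. Unless coNP $\subseteq$ NP/poly, $\mathfrak F$ has uniform kernels if and only if $\mathrm{vc}$ is bounded on $\mathfrak F$.*

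*Proof.* Since $r(\mathcal F)\le\max(1,\mathrm{vc}(\mathcal F))$, the "if" direction follows from Theorem 16.

For the converse, take $\mathcal F\in\mathfrak F$ with $d=\mathrm{vc}(\mathcal F)-1\ge3$. The class $\mathcal C_d$ is closed under minors and disjoint unions, so its minimal forbidden minors form a finite family $\mathcal F_d$ of connected graphs. Hence $\mathcal F'=\mathcal F\cup\mathcal F_d$ belongs to $\mathfrak F$.

Every connected minor of a graph in $\mathcal C_d$ has a vertex cover of size at most $d$. So no graph in $\mathcal C_d$ has an $\mathcal F$-minor, and $\mathcal C_d$ is exactly the class of graphs without an $\mathcal F'$-minor. By Lemmas 18 and 19, $\mathcal F'$-Deletion has no kernel of size $\mathcal O(k^{d-\varepsilon})$. If $\mathrm{vc}$ is unbounded on $\mathfrak F$, this rules out a common exponent. ∎

## 7 Conclusion

We gave a kernel of explicit degree for every Planar $\mathcal F$-Deletion problem. For Treewidth-$\eta$ Deletion with $\eta\ge1$, its exponent $\eta+1$ is optimal unless coNP $\subseteq$ NP/poly. We do not know whether the factor $\log^2k$ can be removed, as it can for $\eta=1$ [21]. We also made no attempt to bound the constant factors, which depend on the number of types.

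The exponent $r(\mathcal F)+1$ is attained for every value of $r$, but not by every family. For example, $d$-Path Vertex Cover [3] and Treedepth-$\eta$ Deletion [12] have smaller kernels when $d$ and $\eta$ are large. Finding the optimal exponent of each individual family remains open. A natural first case is Outerplanar Deletion, whose exponent now lies between 2 and 3.

## A Additional Material to Section 2

All tree decompositions in the appendix are rooted, have bags of size at most $\omega$, and have at most two children per node. For graphs of treewidth less than $\omega$, they can be computed in polynomial time [5]. For a node $a$, let $B_a$ be its bag and $V_a$ the union of the bags in its subtree. A connected set that meets $V_a$ and avoids $B_a$ is contained in $V_{a'}$ for a child $a'$ of $a$.

*Proof of Observation 1.* Extend the $t$ sets to a partition of the component into $t$ connected sets, and contract each of them. We obtain a connected graph $J$ on $t$ vertices, each adjacent to all of $T$. A connected graph with maximum degree less than $h$ and no path on $h$ vertices has fewer than $(h+1)^h$ vertices. So $J$ contains a path on $h$ vertices or a $K_{1,h}$ as a subgraph.

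At least $r^2$ vertices of $J$ lie outside this subgraph. By contracting one of them into $T$ for each pair of vertices of $T$, we make $T$ a clique. Hence $H$ has a minor consisting of $K_r$ completely joined to a path on $h$ vertices, or to $K_{1,h}$. The first graph contains the member of $\mathcal F$ from the first condition in the definition of $r(\mathcal F)$. The second contains the member from the second condition. ∎

*Proof of Observation 2.* Take a minor model of $J$. For each edge of $J$, keep one edge between the corresponding branch sets. In each branch set, keep a minimal tree containing the endpoints of the kept edges, or a single vertex if there are none. The resulting subgraph has at most $j$ components. By minimality, distinct edges at a vertex lead to distinct kept edges leaving its branch set, and there are fewer than $j$ of those. ∎

*Proof of Proposition 3.* Gupta et al. [13] give a deterministic polynomial-time algorithm that finds a solution $X_0$ of size at most $\alpha\cdot\mathrm{opt}(G)$, where $\alpha$ depends only on $\mathcal F$. If $|X_0|>\alpha k$, then $\mathrm{opt}(G)>k$.

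Otherwise, treat each component $J$ of a member of $\mathcal F$ separately, starting with $H=G\setminus X_0$. While $H$ has a $J$-minor, choose a deepest node $a$ of a tree decomposition of $H$ such that $H[V_a]$ has a $J$-minor. Record $B_a$ and delete $V_a$ from $H$. Since $J$ is connected, the choice of $a$ ensures that every model of $J$ meeting $V_a$ also meets $B_a$.

If there are at least $k+3\omega\nu+1$ rounds, the deleted sets contain the required disjoint connected sets. If there are fewer, the recorded bags have $\mathcal O(k)$ vertices in total and meet every model of $J$ in $G\setminus X_0$. Let $X$ consist of $X_0$ and the recorded bags of all $J$ for which the second outcome occurs. ∎

## B Additional Material to Section 3

*Proof of Observation 6.* We use induction on $j$, the case $j=0$ being trivial. In a tree decomposition of $H$, choose a deepest node $a$ such that $V_a$ contains more than $\omega$ members of one family, say $\mathcal D_j$. One of these members avoids $B_a$. It lies in a component of $H\setminus B_a$ that is contained in $V_a$.

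In any family, at most $\omega$ members meet $B_a$, and at most $\omega$ lie in $V_{a'}$ for each child $a'$. Thus at least $3\omega(j-1)$ members of each family avoid $V_a$. Apply induction to $H\setminus V_a$ and these members of $\mathcal D_1,\dots,\mathcal D_{j-1}$, obtaining a set $Z'$. Every component of $H\setminus(V_a\cup Z')$ is a component of $H\setminus(B_a\cup Z')$, so $Z=B_a\cup Z'$ is as required. ∎

## C Additional Material to Section 4

*Proof of Observation 10.* For every $U\subseteq V\setminus X$, any tree decomposition of $G\setminus X$ has a bag $\Sigma$ such that each component of $G\setminus(X\cup\Sigma)$ contains at most $|U|/2$ vertices of $U$ [5].

We proceed from the root down. The children of the root have no neighbors outside $X$. Given a piece $C$ with $|N(C)\setminus X|\le4\omega$, choose such a bag $\Sigma_1$ for $U=N(C)\setminus X$ and such a bag $\Sigma_2$ for $U=C$. Put $\sigma(C)=(\Sigma_1\cup\Sigma_2)\cap C$. As $C$ is connected, $\Sigma_2$ meets $C$, and each child $C'$ has at most $|C|/2$ vertices.

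The child $C'$ lies in one component of $G\setminus(X\cup\Sigma_1)$. A neighbor of $C'$ outside $X\cup\Sigma_1\cup\Sigma_2$ lies in this component and in $N(C)$, so there are at most $2\omega$ such neighbors. Hence $|N(C')\setminus X|\le4\omega$. ∎

*Proof of Observation 11.* Start with $W'_T$ and $\mathcal L'_T$ empty, and repeat the following. Add to $\mathcal L'_T$ all pieces of $\mathcal L_T$ with no neighbor in $W_T\setminus W'_T$. If (a) holds, stop. Otherwise Lemma 4 applies to the bipartite graph of adjacencies between $W_T\setminus W'_T$ and $\mathcal L_T\setminus\mathcal L'_T$. Add the two resulting sets to $W'_T$ and $\mathcal L'_T$, and keep the assignment. Properties (b) and (c) are preserved, and $W'_T$ grows in every round except the last. ∎

*Proof of Observation 15.* Take a tree decomposition of $G\setminus X$. For each vertex of $N(X)$, choose a node whose bag contains it. Let $I$ be the closure of the chosen nodes under least common ancestors. It is standard (see, e.g., [20]) that $|I|\le2m$ and that each component of the tree minus $I$ has at most two neighbors in $I$. As nodes have at most two children, there are at most $2|I|+1$ such components.

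Let $P_0=X\cup\bigcup_{a\in I}B_a$. For each component, let $P_i$ be the union of its bags minus $P_0$, and discard empty sets. These sets partition $V\setminus P_0$ and have no neighbors in $X$. Each $N(P_i)$ lies in the at most two bags of $I$ adjacent to the component. Hence $N(P_i)\subseteq P_0\setminus X$ and $|N(P_i)|\le2\omega$, so $P_i\cup N(P_i)$ is a $2\omega$-protrusion. ∎
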